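# Multi-point boundary connectivities in critical percolation and the FK-Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the probability that $n$ boundary points are divided among critical clusters according to a given partition, for every $n$ and every partition without singletons. The answer is an explicit combination of convergent integrals along vertical lines. It is proved for triangular-lattice site percolation and for the FK-Ising model, where formulas were known for $n\le4$. For the other random-cluster models with $1\le Q<4$ it is conditional on the standard crossing formula in polygons. We also obtain all multiple-SLE pure partition functions for every $\kappa\in(0,8)$, and show that the value $b=-5/8$ governs the leading logarithm of percolation connectivities for all $n$.

## 1 Introduction

Cardy's crossing formula [1], proved by Smirnov [2], showed that conformal field theory can compute geometric probabilities in critical percolation. The relevant theory has zero central charge and is logarithmic. Gurarie and Ludwig [3] proposed that a chiral field of dimension $h\neq0$ in such a theory obeys
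$$\phi(z)\phi(0)=z^{-2h}\Big[1+\frac hb z^2\big(t(0)+\log z\;T(0)\big)+\dots\Big].\tag{1.1}$$
Here $T$ is the stress tensor, $t$ is its logarithmic partner and $b$ is a universal number.

Boundary connectivities give this structure a geometric meaning. Gori and Viti [4] conjectured a universal ratio of four-point connectivities in the $Q$-color Potts model, and found a logarithm with $b=-5/8$ in percolation. Camia and Feng [5] established scaling limits of connectivities and the presence of the logarithm. Cai [6] then proved the four-point formulas for percolation and FK-Ising, together with their analogues for conformal loop ensembles with $4<\kappa<8$. Both [4] and [6] select solutions of an ordinary differential equation in the cross-ratio. For $n\ge5$ there are several cross-ratios, and we know of no proved formula.

Another route is to shrink the wired sides of a polygon, whose crossing probabilities are given by the pure partition functions of multiple SLE [7, 8]. Cai mentions this route but regards it as impractical already for $n=4$, because these functions are hard to write down. Their general Coulomb gas expressions [9–13] invert the meander matrix or use a quantum group at generic parameter. Both methods degenerate at $\kappa=6$ and $\kappa=16/3$. Direct formulas exist for at most four curves and for the rainbow pattern [14, 15]. Related amplitudes for boundary visits of one SLE curve were predicted in [16].

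In this paper we make the second route work for all $n$. We keep the Dotsenko–Fateev integrand [9], but integrate along vertical lines passing *between* the marked points. These integrals are related to the pure partition functions by a triangular matrix with unit diagonal, so no value of $\kappa$ is exceptional. The lines can also be kept away from the sides that shrink, which makes the limit elementary. The other tools are borrowed: the uniqueness theorem of Flores and Kleban [11], contour manipulations of the kind used by Kytölä and Peltola [12], and a one-arm coupling as in [5, 17].

Sec. 2 defines the connectivities and states the formula. Sec. 3 derives it for small wired arcs. Sec. 4 gives explicit cases and the logarithmic term, and Sec. 5 passes from arcs to lattice points. Three appendices contain the analytic details.

## 2 Boundary connectivities in the $Q$-color Potts model

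The critical Fortuin–Kasteleyn (FK) measure on a piece of the square lattice gives a bond configuration the weight $p^{\#\text{open}}(1-p)^{\#\text{closed}}Q^{\#\text{clusters}}$, with $p=\sqrt Q/(1+\sqrt Q)$. We take $1\le Q<4$ and free boundary conditions. At $Q=1$ we also consider critical site percolation on the triangular lattice. Set
$$\sqrt Q=-2\cos\pi a,\quad \tfrac23\le a<1,\qquad \kappa=\frac4a,\qquad h=2a-1,\qquad [m]=\frac{\sin m\pi a}{\sin\pi a}.\tag{2.1}$$
The number $[m]$ is an integer polynomial in $[2]=-\sqrt Q$, with the parity of $m-1$. This defines it also at integer $a$.

Let $\mathcal D$ be a polygon with sides parallel to lattice axes, approximated by lattice polygons of mesh $\delta$. Mark boundary points $u_1,\dots,u_n$ away from the corners. Let $\varphi$ map $\mathcal D$ conformally onto the upper half plane, with $x_j=\varphi(u_j)$ and $x_1<\dots<x_n$.

The clusters induce a non-crossing partition of the marked points. We write $P^\delta_\sigma$ for the probability that it equals $\sigma$, and $|\sigma|$ for the number of blocks. As in [4], we consider the set $\mathcal N_n$ of non-crossing partitions without singletons. The universal ratio of [4] is the case $\sigma=(14)(23)$ of
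$$R_\sigma=\lim_{\delta\to0}\frac{P^\delta_\sigma}{\sum_{\tau\in\mathcal N_n}P^\delta_\tau}.\tag{2.2}$$

*The integrals—* For $z,z'$ with different real parts, let $\langle z,z'\rangle$ be whichever of $\pm(z-z')$ has positive real part. To charges $e_p$ at points $z_p$ associate
$$f=\prod_{p<q}\langle z_p,z_q\rangle^{2ae_pe_q},\tag{2.3}$$
with principal powers. The points $x_j$ cut the real axis into gaps numbered $0,\dots,n$ from left to right. Let $k=(k_0,\dots,k_n)$ be non-negative integers with sum $n$. Choose distinct reals $c_1,\dots,c_n$, with $k_j$ of them in gap $j$, and put $w_r=c_r+it_r$. With charge $1$ at each $x_j$ and $-1$ at each $w_r$, define
$$J_k(x)=\nu^{-n}\int_{\mathbb R^n}f\,dt,\qquad \nu=\int_{\mathbb R}\frac{dt}{(t^2+\frac14)^{a}}=\frac{2\pi\,\Gamma(2a-1)}{\Gamma(a)^2}.\tag{2.4}$$
The integral converges absolutely, is real, and does not depend on the choice of the $c_r$ (Appendix A). When $k_0=k_n=0$ we list only $k_1,\dots,k_{n-1}$.

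*The coefficients—* Put $D_{ij}=\sum_{l=i}^{j-1}(k_l-1)$. For $\tau\in\mathcal N_n$ let
$$M_k(\tau)=\prod_{\{i_1<\dots<i_p\}\in\tau}\frac{[D_{i_1i_p}]}{\sqrt Q}\prod_{l=1}^{p-1}[D_{i_li_{l+1}}+1].\tag{2.5}$$
Finally, define $k(\sigma)$ by $k_0=0$ and by $k_j=2,1,0$ according as $j$ is the first, an intermediate or the last element of its block.

**Theorem 1.** *The matrix $M_{k(\sigma)}(\tau)$, with $\sigma,\tau\in\mathcal N_n$, has entries in $\mathbb Z[Q]$ and is triangular with diagonal $(-1)^{|\sigma|}$. Let $\mathcal P_\tau$ be the solution of*
$$\sum_{\tau\in\mathcal N_n}M_{k(\sigma)}(\tau)\,\mathcal P_\tau(x)=J_{k(\sigma)}(x),\qquad\sigma\in\mathcal N_n.\tag{2.6}$$
*For site percolation and for $Q=2$ there are numbers $\lambda_\delta>0$, depending only on the model and the mesh, such that for all $n\ge2$ and $\sigma\in\mathcal N_n$*
$$\lim_{\delta\to0}\lambda_\delta^{-n}P^\delta_\sigma=\prod_{j=1}^n|\varphi'(u_j)|^h\;\mathcal P_\sigma(x).\tag{2.7}$$
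*Moreover $\mathcal P_{(1\dots n)}>0$, so that $R_\sigma=\mathcal P_\sigma/\sum_\tau\mathcal P_\tau$. The same conclusions hold for any $1\le Q<4$ for which Eq. (3.4) below holds.*

## 3 Wired arcs and conformal symmetry

*Crossing probabilities in polygons—* Let $a>1/2$, that is $0<\kappa<8$, and put $h_0=(3a-2)/4$. Let $\mathcal S_N$ be the space of smooth functions of $y_1<\dots<y_{2N}$ that satisfy
$$\frac1a\partial_j^2F=\sum_{i\ne j}\Big[\frac{h_0}{(y_j-y_i)^2}+\frac{\partial_i}{y_j-y_i}\Big]F,\qquad j=1,\dots,2N,\tag{3.1}$$
$$\sum_i\big[y_i^{m}\partial_i+mh_0y_i^{m-1}\big]F=0,\qquad m=0,1,2,\tag{3.2}$$
and a bound $|F|\le C\prod_{i<j}\max\big(y_j-y_i,(y_j-y_i)^{-1}\big)^p$ for some $C,p$. Write $\ell_jF$ for the limit of $(y_{j+1}-y_j)^{2h_0}F$ as $y_j$ and $y_{j+1}$ merge. We use three known results.

First, if $F\in\mathcal S_N$ and $\ell_jF=0$ for all $j$, then $F=0$ [11, Part II, Lemma 1].

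Second, to each non-crossing pairing $\alpha$ of $\{1,\dots,2N\}$ corresponds a pure partition function $Z_\alpha\in\mathcal S_N$ [11, 13]. We call the pairs links. One has $Z_\emptyset=1$ and
$$\ell_jZ_\alpha=\begin{cases}Z_{\alpha\setminus\{j,j+1\}}&\text{if }\{j,j+1\}\in\alpha,\\0&\text{otherwise.}\end{cases}\tag{3.3}$$

Third, wire each of $n$ disjoint boundary arcs of $\mathcal D$ separately, and leave the rest of the boundary free. For site percolation, wired means open. Let $(y_{2j-1},y_{2j})$ be the images of the arcs under $\varphi$. Non-crossing partitions $\sigma$ of the arcs correspond bijectively to pairings $\alpha(\sigma)$: a block $\{i_1<\dots<i_p\}$ gives the links $\{2i_1-1,2i_p\}$ and $\{2i_l,2i_{l+1}-1\}$ for $l<p$. Then
$$\lim_{\delta\to0}\mathbb P[\text{the arcs are partitioned as }\sigma]=p_\sigma(y):=\frac{Q^{|\sigma|/2}Z_{\alpha(\sigma)}}{\sum_\tau Q^{|\tau|/2}Z_{\alpha(\tau)}},\tag{3.4}$$
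where the sum includes partitions with singletons. This is [7, Theorem B.1] for site percolation and [8, Theorem 1.8] for $Q=2$. For the remaining models it is conjectured in [8].

*Line integrals and pure partition functions—* Put charge $1/2$ at each $y_i$. Given non-negative integers $k=(k_0,\dots,k_{2N})$ with sum $N$, draw $k_i$ vertical lines through gap $i$, each carrying a charge $-1$. Set $I_k(y)=\nu^{-N}\int_{\mathbb R^N} f\,dt$. We identify $I_k$ in four steps.

*Obs. 1:* $I_k\in\mathcal S_N$. This is proved in Appendix A.

*Obs. 2:* If $k_j=0$ then $\ell_jI_k=0$. Otherwise
$$\ell_jI_k=[k_j]\,I_{k'},\tag{3.5}$$
where $k'$ replaces the three entries $k_{j-1},k_j,k_{j+1}$ by the single entry $k_{j-1}+k_j+k_{j+1}-1$. This is proved in Appendix B.

*Obs. 3:* For a link $\{i<j\}$ let $m_{ij}=k_i+\dots+k_{j-1}-(j-i-1)/2$. This is the number of lines under the link minus the number of links strictly under it. Then
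$$I_k=\sum_\alpha L_k(\alpha)Z_\alpha,\qquad L_k(\alpha)=\prod_{\{i<j\}\in\alpha}[m_{ij}].\tag{3.6}$$
We argue by induction on $N$, the case $N=0$ being trivial. Deleting a link $\{j,j+1\}$ and one line under it leaves all other $m$'s unchanged. Hence $L_k(\alpha)=[k_j]L_{k'}(\alpha\setminus\{j,j+1\})$ whenever $\{j,j+1\}\in\alpha$, read as zero if $k_j=0$. By Eqs. (3.3) and (3.5), every $\ell_j$ annihilates the difference of the two sides of Eq. (3.6). The difference lies in $\mathcal S_N$, so it vanishes.

*Obs. 4:* Let $k^\alpha_i=1$ if $i$ is the left end of a link of $\alpha$, and $k_i^\alpha=0$ otherwise. Then $L_{k^\alpha}(\alpha)=1$, since every $m$ equals one. Moreover
$$L_k(\alpha)\ne0\quad\Longrightarrow\quad\sum_{i\ge l}k_i\ge\sum_{i\ge l}k_i^\alpha\quad\text{for all }l.\tag{3.7}$$
Indeed, the $m$ of a link is the sum of $m-1$ over the links immediately under it, plus the number of lines lying under it and under no smaller link. Since $[0]=0$, induction from the innermost links shows that $L_k(\alpha)\neq0$ forces every $m\ge1$. Each link therefore covers at least as many lines as links, itself included. Summing over the outermost of the links with left end $\ge l$ gives Eq. (3.7).

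The inequalities in Eq. (3.7) define a partial order on vectors, and $k^\alpha$ determines $\alpha$. The matrix $\mathsf L_{\beta\alpha}=L_{k^\beta}(\alpha)$ is thus triangular with unit diagonal, and we have proved the following.

**Theorem 2.** *For every $\kappa\in(0,8)$ and every non-crossing pairing $\alpha$,*
$$Z_\alpha=\sum_\beta(\mathsf L^{-1})_{\alpha\beta}\,I_{k^\beta}.\tag{3.8}$$
*Here $\mathsf L^{-1}=\sum_{r\ge0}(1-\mathsf L)^r$ is a finite sum, and its entries are integer polynomials in $2\cos(4\pi/\kappa)$.*

*Shrinking the arcs—* Now take $1/2<a\le1$ and $N=n$. Given $k=(k_0,\dots,k_n)$, set $\tilde k_{2j}=k_j$ and $\tilde k_{2j-1}=0$, so that no line crosses a wired arc.

A singleton $\{j\}$ of $\tau$ gives the link $\{2j-1,2j\}$, which has $m=0$. Only $\tau\in\mathcal N_n$ therefore contribute to $I_{\tilde k}$. For $i<j$, the links $\{2i-1,2j\}$ and $\{2i,2j-1\}$ have $m=D_{ij}$ and $m=D_{ij}+1$ respectively. Eq. (3.6) becomes
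$$I_{\tilde k}=\sum_{\tau\in\mathcal N_n}M_k(\tau)\,Q^{|\tau|/2}Z_{\alpha(\tau)}.\tag{3.9}$$

We can now check the algebraic claims of Theorem 1.

- The entry $k_j(\tau)$ counts the left ends of $\alpha(\tau)$ among $2j-1$ and $2j$. If there is only one, it is $2j$, so $k(\tau)$ determines $\tau$. Eq. (3.7) with $l=2j-1$ then gives triangularity.
- The points between consecutive elements of a block form complete blocks, and each complete block contributes zero to $\sum(k_l-1)$. On the diagonal we thus have $D_{i_1i_2}=D_{i_1i_p}=1$ and $D_{i_li_{l+1}}=0$ for $l\ge2$. Each block gives $[2]/\sqrt Q=-1$.
- Since $D_{i_1i_p}=\sum_lD_{i_li_{l+1}}$, the product of brackets for one block is odd in $\sqrt Q$. Hence $M_k(\tau)\in\mathbb Z[Q]$.

Let $y_{2j-1},y_{2j}\to x_j$ for all $j$, and put $\varepsilon_j=y_{2j}-y_{2j-1}$. No line is pinched, so dominated convergence gives $\prod_j\varepsilon_j^{-a/2}I_{\tilde k}\to J_k$. Inverting Eq. (3.9) for the vectors $k(\sigma)$ shows that
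$$\prod_j\varepsilon_j^{-a/2}\;Q^{|\tau|/2}Z_{\alpha(\tau)}\to\mathcal P_\tau .$$
Consequently
$$J_k=\sum_{\tau\in\mathcal N_n}M_k(\tau)\,\mathcal P_\tau\qquad\text{for every }k.\tag{3.10}$$

For the denominator of Eq. (3.4), Appendix B shows that $\prod_j\varepsilon_j^{2h_0}Z_{\alpha(\tau)}$ tends to one if all blocks of $\tau$ are singletons, and to zero otherwise. Since $a/2+2h_0=h$, we obtain in summary
$$\prod_j\varepsilon_j^{-h}\;p_\sigma(y)\longrightarrow Q^{-n/2}\,\mathcal P_\sigma(x),\qquad\sigma\in\mathcal N_n.\tag{3.11}$$

## 4 Analytic expressions for the connectivities

For $k=(2,1,\dots,1)$, any block not containing the point $1$ has $D_{i_1i_p}=0$. The connectivity of $n$ points in one cluster is therefore a single integral,
$$\mathcal P_{(1\dots n)}=-\nu^{-n}\prod_{i<j}(x_j-x_i)^{2a}\int_{\mathbb R^n}\prod_{r,j}\langle w_r,x_j\rangle^{-2a}\prod_{r<s}\langle w_r,w_s\rangle^{2a}\,dt.\tag{4.1}$$
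Two lines pass between $x_1$ and $x_2$, and one passes through each later bounded gap.

For $n=2$, the merging rule of Appendix B gives $\mathcal P_{(12)}=C_Q(x_2-x_1)^{-2h}$ with $C_Q=\sqrt Q\,K/(2\nu^2)>0$. Here
$$K=\int_{\mathbb R^2}\frac{|t_1-t_2|^{2a}\,dt}{(t_1^2+\frac14)^{2a}(t_2^2+\frac14)^{2a}}=\frac{8\pi^2\,\Gamma(3a-1)\Gamma(2a-1)}{\Gamma(2a)\Gamma(a)^3},\tag{4.2}$$
by the Cauchy form of Selberg's integral [18].

For $n=4$ the matrix is diagonal, and
$$R_{(14)(23)}=\frac{J_{220}}{J_{220}+J_{202}-J_{211}}.\tag{4.3}$$
For $n=5$, the first new case, Eq. (2.6) gives
$$\begin{aligned}\mathcal P_{(12345)}&=-J_{2111},&\mathcal P_{(15)(234)}&=J_{2210},\\ \mathcal P_{(123)(45)}&=J_{2102},&\mathcal P_{(125)(34)}&=J_{2120}-J_{2210},\\ \mathcal P_{(145)(23)}&=J_{2201},&\mathcal P_{(12)(345)}&=J_{2021}-J_{2120}+J_{2210}.\end{aligned}\tag{4.4}$$

*Q=1; Percolation—* Here $a=2/3$ and $h=1/3$. The logarithm appears when two neighboring points collide.

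**Theorem 3.** *Let $Q=1$, $x_j=\xi-\varepsilon/2$ and $x_{j+1}=\xi+\varepsilon/2$, with the other points fixed. Then as $\varepsilon\to0$*
$$\mathcal P_\sigma=C_1\,\varepsilon^{-2/3}\Big(1-\frac8{15}\,\varepsilon^2\log\varepsilon\;\mathcal T_\xi\Big)\mathcal P_{\sigma'}+A_\sigma\,\varepsilon^{-1/3}+O(\varepsilon^{4/3}),\tag{4.5}$$
*where $A_\sigma$ does not depend on $\varepsilon$ and*
$$\mathcal T_\xi=\sum_{i\ne j,j+1}\Big[\frac{h}{(\xi-x_i)^2}+\frac{\partial_i}{\xi-x_i}\Big].$$
*The partition $\sigma'$ is $\sigma$ with the block $\{j,j+1\}$ removed. We set $\mathcal P_\emptyset=1$, and $\mathcal P_{\sigma'}=0$ if $\{j,j+1\}$ is not a block.*

The proof is in Appendix C. The operator $\mathcal T_\xi$ is the insertion of $T(\xi)$ prescribed by the conformal Ward identity. Comparison with Eq. (1.1) gives $h/b=-8/15$, that is $b=-5/8$, for every $n\ge4$. For $n=4$ the relative correction is $-\frac8{45}\eta^2\log\eta$, where $\eta=x_{21}x_{43}/(x_{31}x_{42})$ and $x_{ij}=x_i-x_j$. This agrees with [4, 6].

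*Q=2; Ising model—* Here $a=3/4$ and $h=1/2$. Eq. (2.7) holds unconditionally, and each $\mathcal P_\sigma$ is an integer combination of the $J_k$.

*Q=3; Three-color Potts model—* Here $a=5/6$ and $h=2/3$, and Eq. (2.7) is conditional on Eq. (3.4). The authors of [8] expect Eq. (3.4) to follow from convergence of interfaces to SLE, which is announced in the preprint [19]. We do not carry out that deduction.

*Q=4; Four-color Potts model—* Theorem 1 does not cover this case, but $a=1$ gives a check on the formulas. All $J_k$ are then rational functions, as is known for fused partition functions at $\kappa=4$ [20].

Let $\mathsf r_j$ denote taking the residue at $x_j$ in one variable. Since $\nu=2\pi$, a line in gap $j$ acts as $\mathsf r_1+\dots+\mathsf r_j$, and $\sum_j\mathsf r_j=0$. The operation $\mathsf r_j^2$ multiplies by $-2$ and turns the charge at $x_j$ into $-1$, so $\mathsf r_j^3=0$. The numerator of Eq. (4.3) is therefore $\mathsf r_1^2\mathsf r_2^2f$, and the denominator is
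$$\mathsf r_1^2(\mathsf r_2^2+\mathsf r_2\mathsf r_4+\mathsf r_4^2)f=\tfrac12\mathsf r_1^2(\mathsf r_2^2+\mathsf r_3^2+\mathsf r_4^2)f.$$
The last three terms are in the proportion $\eta^4:1:(1-\eta)^4$. Hence Eq. (4.3) equals $\eta^4/(1-\eta+\eta^2)^2$, the expression conjectured in [4].

## 5 The lattice limit

It remains to replace the small wired arcs by single vertices. We use the FKG inequality, comparison of boundary conditions and the Russo–Seymour–Welsh (RSW) bounds. The latter say that a rectangle of fixed shape is crossed with probability bounded below, even with free boundary conditions. They are classical for percolation and are proved in [21] for $1\le Q<4$. For site percolation, read sites for edges below.

Call an open path joining the two straight sides of a half-annulus an *arch*. Applying RSW at successive scales gives $\gamma>0$ such that, under the free measure on a half-annulus with radii $s<s'$ and $s\gg\delta$,
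$$\mathbb P[\text{there is no arch}]\le C(s/s')^\gamma.\tag{5.1}$$

Fix a reference polygon $\mathcal D_*$ with two marked points. Define $\lambda_\delta$ so that $\lambda_\delta^{-2}P^\delta_{(12)}$ in $\mathcal D_*$ equals the right side of Eq. (2.7) for every $\delta$. Let $\Lambda^j_r$ be the part of the lattice domain within distance $r$ of the $j$-th marked vertex. Fix $r_0$ so that, in both polygons, the $\Lambda^j_{r_0}$ are disjoint copies of the same lattice half-disc. Take $\delta\ll\varepsilon\ll r\ll r_0$.

Let $\mathbb P^\varepsilon$ be the measure in which arcs $X_j$ of length $\varepsilon$, centered at the marked points, are wired separately. For $\varepsilon=0$, let $X_j$ be the marked vertex itself. (In site percolation, forcing these vertices open gives a factor $2^n$, which cancels in the ratios below.) Let $E_\sigma$ be the event that the $X_j$ are partitioned as $\sigma$. Let $\mathcal A_j$ be the event that $X_j$ is connected to the outer boundary of $\Lambda^j_r$, and put $\mathcal A=\bigcap_j\mathcal A_j$. Since $\sigma$ has no singletons, $E_\sigma\subset\mathcal A$.

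*Coupling—* We first show that
$$\big|\mathbb P^\varepsilon[E_\sigma\mid\mathcal A]-\mathbb P^0[E_\sigma\mid\mathcal A]\big|\le Cn(\varepsilon/r)^\gamma.\tag{5.2}$$
Sample three configurations edge by edge with common uniform variables. Two of them follow the conditional measures in Eq. (5.2). The third, $\omega_0$, follows the free measure on the half-annuli $\Lambda_r^j\setminus\Lambda^j_\varepsilon$ and is closed elsewhere. The event $\mathcal A$ is increasing. By FKG and comparison of boundary conditions, the first two configurations therefore dominate $\omega_0$, whatever the adaptive order of sampling.

Explore outwards from each $\Lambda^j_\varepsilon$ up to the innermost arch of $\omega_0$, revealing all edges on or inside it and none beyond. By Eq. (5.1), all $n$ arches exist except with probability $Cn(\varepsilon/r)^\gamma$. They are then open in both conditioned configurations, and $\mathcal A$ forces each $X_j$ to be joined to its arch.

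The unrevealed edges now have the same law in both: each arch is wired and conditioned to reach the outer boundary of $\Lambda_r^j$. Sample them identically. The two partitions then coincide, which proves Eq. (5.2).

*Factorization—* Let $\theta(\varepsilon)$ be the probability of $\mathcal A_j$ in $\Lambda^j_{r_0}$ with free outer boundary, and $\theta^{\rm w}(\varepsilon)$ the same with wired outer boundary. Neither depends on $j$ or on the polygon. Conditioning on the outermost arch in $\Lambda^j_{r_0}\setminus\Lambda^j_r$ gives $\theta\ge\big(1-C(r/r_0)^\gamma\big)\theta^{\rm w}$. Given everything outside $\Lambda_{r_0}^j$, the probability of $\mathcal A_j$ lies between $\theta$ and $\theta^{\rm w}$. Therefore
$$\mathbb P^\varepsilon[\mathcal A]=\theta(\varepsilon)^n\big(1+O(r^\gamma)\big),\tag{5.3}$$
uniformly in $\delta$ and $\varepsilon$, including $\varepsilon=0$.

By RSW, with probability at least $c(r)>0$ all the half-annuli $\Lambda^j_r\setminus\Lambda_{r/2}^j$ contain arches that are joined to one another. FKG then gives
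$$\mathbb P^\varepsilon[E_{(1\dots n)}\mid\mathcal A]\ge c(r).\tag{5.4}$$

*Proof of Eq. (2.7)—* Put $S_\delta(\varepsilon)=\mathbb P^\varepsilon[E_\sigma]/\mathbb P_*^\varepsilon[E_{(12)}]^{n/2}$, where the star refers to $\mathcal D_*$. By Eq. (5.3), conditioning both probabilities on $\mathcal A$ changes this ratio by a factor $1+O(r^\gamma)$, because the powers of $\theta$ cancel. Eqs. (5.2) and (5.4) then give
$$S_\delta(0)=\big(1+O(r^\gamma)\big)S_\delta(\varepsilon)+O_r(\varepsilon^\gamma).\tag{5.5}$$

The images of the arcs have lengths $\varepsilon_j\sim|\varphi'(u_j)|\varepsilon$. By Eqs. (3.4) and (3.11), $\lim_{\varepsilon\to0}\lim_{\delta\to0}S_\delta(\varepsilon)$ is the right side of Eq. (2.7), divided by the power $n/2$ of its two-point counterpart in $\mathcal D_*$. Sending $\delta$, then $\varepsilon$, then $r$ to zero in Eq. (5.5) shows that $S_\delta(0)$ has the same limit. By the definition of $\lambda_\delta$, this is Eq. (2.7).

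For $\sigma=(1\dots n)$, Eqs. (5.3) and (5.4) bound $S_\delta(0)$ away from zero. This completes the proof of Theorem 1.

## 6 Conclusions

We have computed the boundary connectivities of critical percolation and of the FK-Ising model for any number of points. This extends the four-point lattice formulas conjectured in [4] and proved in [6]. The same integrals give every pure partition function for $0<\kappa<8$, and they yield the logarithmic term of Eq. (1.1) inside arbitrary percolation connectivities.

Two limitations remain. For the other FK models with $1\le Q<4$, the lattice statement depends on Eq. (3.4). At $Q=4$ the estimate (5.1) is also unavailable, so passing from arcs to points would need a different argument.

## A Convergence and differential equations

*Convergence—* Consider $N$ lines and positive charges on the real axis with total charge $N$. This covers both $I_k$ and $J_k$. Suppose the lines are at distance at least $d$ from the real points and at most $d'$ from one another, where $d\le1\le d'$. Then
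$$|w_r-y_i|\ge \tfrac d2(1+|t_r|),\qquad|w_r-w_s|\le d'(1+|t_r|)(1+|t_s|).$$
The product of the factors of $f$ that contain some $w_r$ is therefore bounded by
$$C\,d'^{\,aN(N-1)}d^{-2aN^2}\prod_r(1+|t_r|)^{-2a},\tag{A.1}$$
which is integrable for $a>1/2$.

Differentiating $f$ only multiplies it by bounded functions of $t$, so the integral is smooth. By Cauchy's theorem and the symmetry of $f$ in the $w_r$, it depends only on the number of lines in each gap. It is real because $t\to-t$ conjugates $f$. Placing the lines in the middle thirds of the bounded gaps, and at distance between 1 and 2 from the nearest point in the unbounded ones, gives the power bound required in $\mathcal S_N$. The arguments of all factors are bounded, so the integral and its derivatives are holomorphic in $\operatorname{Re}a>1/2$.

*Null-vector equations—* Put $\Delta_p=ae_p^2+(a-1)e_p$. This equals $1,h_0,h$ for $e_p=-1,\frac12,1$. With $v(\xi)=\sum_pe_p/(\xi-z_p)$, partial fractions give
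$$\sum_p\Big[\frac{\Delta_p}{(\xi-z_p)^2}+\frac{\partial_p}{\xi-z_p}\Big]f=\big(av^2+(1-a)v'\big)f.\tag{A.2}$$
Now add a charge $1/2$ at $\xi=y_j$. This multiplies $f$ by $\prod_p\langle\xi,z_p\rangle^{ae_p}$ and turns the right side into $(av^2+v')f=a^{-1}\partial_\xi^2f$. On the left, the term with $z_p=w_r$ is $\partial_{w_r}\big(f/(\xi-w_r)\big)$, which integrates to zero. This proves Eq. (3.1).

*Möbius covariance—* The integral $I_k$ is translation invariant and homogeneous of degree $N(1-3a/2)=-2Nh_0$. This is Eq. (3.2) for $m=0,1$. For $m=2$ we use a total-derivative identity of the type found in [12]. Since the total charge vanishes,
$$\sum_i(y_i^2\partial_i+2h_0y_i)f+\sum_r\partial_{w_r}(w_r^2f)=(1-a)\Big(2\sum_rw_r-\sum_iy_i\Big)f.$$
Let $g_r=\prod_i(w_r-y_i)\prod_{s\ne r}(w_r-w_s)^{-2}$. Summing the residues of $\prod_i(z-y_i)/\prod_s(z-w_s)^2$ gives $\sum_r\partial_{w_r}g_r=2\sum_r w_r-\sum_i y_i$. Also $\partial_{w_r}\log f=-a\,\partial_{w_r}\log g_r$, so $\partial_{w_r}(g_rf)=(1-a)f\,\partial_{w_r}g_r$. Hence
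$$\sum_i(y_i^2\partial_i+2h_0y_i)f=\sum_r\partial_{w_r}\big((g_r-w_r^2)f\big).\tag{A.3}$$
The lines are distinct, so $g_r$ and its derivative are bounded by a polynomial in $|t|$ independent of $a$. For large $a$, the bound (A.1) shows that the right side is absolutely integrable with integral zero. The integral of the left side is holomorphic in $\operatorname{Re}a>1/2$, so it vanishes for all $a>1/2$. This proves Obs. 1.

## B Collision of two points

*Merging lines—* Move $m$ consecutive lines of one gap to a common abscissa. This is allowed by the bound (A.1). For $c_r<c_s$, the factor $\langle w_r,w_s\rangle^{2a}$ tends to $|t_s-t_r|^{2a}q^{\operatorname{sgn}(t_s-t_r)}$, where $q=e^{i\pi a}$. The rest of the integrand is symmetric in these $m$ variables, so we may average the phase over permutations. The inversion generating function gives
$$\sum_{\text{permutations}}q^{m(m-1)/2-2\,\mathrm{inv}}=[1][2]\cdots[m]=:[m]!.$$
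The mutual factors of the merged lines may thus be replaced by
$$\frac{[m]!}{m!}\prod_{r<s\le m}|t_r-t_s|^{2a}.\tag{B.1}$$

*Proof of Obs. 2—* Let $\varepsilon=y_{j+1}-y_j$ and $m=k_j$. If $m=0$, then $\varepsilon^{2h_0}I_k=O(\varepsilon^{2a-1})\to0$.

Otherwise, merge the $m$ lines at the midpoint of the gap. Each interacts with $y_j,y_{j+1}$ through $(t_r^2+\varepsilon^2/4)^{-a}$. By symmetry, restrict to $|t_1|\le|t_r|$ for all $r\le m$ and multiply by $m$. Substitute $t_1=\varepsilon u$. The mutual factors of $w_1,y_j,y_{j+1}$, multiplied by $\varepsilon^{2h_0}dt_1$, become $(u^2+\frac14)^{-a}du$.

Consider the interaction of this neutral triple with the other charges. For $2\le r\le m$ it is
$$|t_r-t_1|^{2a}(t_r^2+\varepsilon^2/4)^{-a}\le4^a.$$
With all the remaining charges it is at most $C(1+|t_1|)^{2a(N-m)-2a(N-1)}\le C$, by the inequalities of Appendix A. Both expressions tend to one almost everywhere as $\varepsilon\to0$.

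The factors not involving the triple form the integrand of $I_{k'}$ with $m-1$ merged lines, and obey the bound (A.1). Dominated convergence applies, and the $u$ integral cancels one factor $\nu^{-1}$. The remaining coefficient is
$$m\,\frac{[m]!}{m!}=[m]\,\frac{[m-1]!}{(m-1)!}.$$
By Eq. (B.1) for $m-1$ lines, this proves Eq. (3.5).

*Simultaneous collisions—* In $I_{k^\beta}$, each gap $(y_{2j-1},y_{2j})$ contains at most one line. Place it at the midpoint and substitute $t=\varepsilon_ju$ as above. After multiplication by $\prod_j\varepsilon_j^{2h_0}$, an occupied gap gives $(u^2+\frac14)^{-a}du$ and an empty gap gives $\varepsilon_j^{2a-1}$. The other factors converge pointwise. They are bounded by $C\prod(1+|t_s|)^{-2a}$, the product being over the remaining lines.

Thus $\prod_j\varepsilon_j^{2h_0}I_{k^\beta}$ has a joint limit as all $\varepsilon_j\to0$. By Theorem 2, so does $\prod_j\varepsilon_j^{2h_0}Z_\alpha$. It must equal the iterated limit given by Eq. (3.3), which is the value used in Sec. 3.

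## C The logarithmic term at $Q=1$

We first expand $J_k$ for $k=k(\sigma)$. Put the $m=k_j\in\{0,1,2\}$ lines of gap $j$ at abscissa $\xi$, and integrate over all other lines. With $\rho_\varepsilon(t)=(t^2+\varepsilon^2/4)^{-4/3}$,
$$J_k=\varepsilon^{4/3}\int_{\mathbb R^m}\prod_r\rho_\varepsilon(t_r)\prod_{r<s}|t_r-t_s|^{4/3}\;\Phi_\varepsilon(t)\,dt.\tag{C.1}$$
The function $\Phi_\varepsilon(t)$ is smooth in $(\varepsilon,t)$ and even in $\varepsilon$. By the inequalities of Appendix A, it and its derivatives are $O((1+|t|)^{4/3})$ for $m=1$, and bounded for $m=2$. Replacing $\Phi_\varepsilon$ by $\Phi_0$ therefore changes the integral by $O(1)$. For $m=0$ we have $J_k=O(\varepsilon^{4/3})$.

*One line—* Suppose the even part $\psi_e$ of a function $\psi$ satisfies $|\psi_e(t)-\psi(0)|\le Ct^2$. Then
$$\int\rho_\varepsilon\psi\,dt=\varepsilon^{-5/3}\psi(0)\int\rho_1\,dt+\int\frac{\psi_e(t)-\psi(0)}{|t|^{8/3}}\,dt+O(\varepsilon^{1/3}),\tag{C.2}$$
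provided $\psi=O(|t|^{4/3})$ at infinity. The error estimate follows from $\int t^2\,\big|\rho_\varepsilon-|t|^{-8/3}\big|\,dt=C\varepsilon^{1/3}$. The second term is the Hadamard finite part $\operatorname{Pf}\int|t|^{-8/3}\psi\,dt$. For $m=1$ this gives $J_k=A\varepsilon^{-1/3}+O(\varepsilon^{4/3})$, where $A$ denotes any quantity independent of $\varepsilon$.

*Two lines—* Let
$$U_\varepsilon(\psi)=\int_{\mathbb R^2}\rho_\varepsilon(t_1)\rho_\varepsilon(t_2)|t_1-t_2|^{4/3}\psi(t)\,dt,$$
so that $U_\varepsilon(1)=K\varepsilon^{-2}$. Suppose $\psi$ is supported in $|t|\ge1$. At most one variable is then small. Use a partition of unity, apply Eq. (C.2) to the small variable, and write $\rho_\varepsilon(t)=|t|^{-8/3}(1+O(\varepsilon^2))$ for variables bounded away from zero. For $\varepsilon\le1$ this gives
$$U_\varepsilon(\psi)=\varepsilon^{-5/3}V(\psi)+W(\psi)+O\big(\varepsilon^{1/3}\|\psi\|_{C^2}\big).\tag{C.3}$$
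The linear functionals $V$ and $W$ are bounded in the $C^2$ norm, and
$$W(\psi)=\operatorname{Pf}\int|t_1t_2|^{-8/3}|t_1-t_2|^{4/3}\psi\,dt.$$

Only the part of $\Phi_0$ that is even under $t\to-t$ contributes. Write it as $\Phi_0(0)+\Psi$, and let $\Psi_2$ be the quadratic Taylor term of $\Psi$. Choose a smooth radial $\chi$ supported in $1\le|t|\le2$, with $\int_0^\infty\chi(t/s)\,ds/s=1$ for $t\ne0$, and decompose $\Psi$ accordingly.

The scales $s>1$ together contribute $A\varepsilon^{-5/3}+O(1)$, by Eq. (C.3). After rescaling, the scales $s<1$ contribute
$$\int_0^1U_{\varepsilon/s}(\psi_s)\,\frac{ds}s,\qquad\psi_s(t)=s^{-2}\Psi(st)\chi(t)=\Psi_2\chi+O(s^2)\ \text{ in }C^2.$$
For $s<\varepsilon$ we have $U_{\varepsilon/s}(\psi_s)=O((s/\varepsilon)^{16/3})$, which contributes $O(1)$. For $s>\varepsilon$ we use Eq. (C.3), extending the integral of its first term to $s=0$ at a cost $O(1)$. Altogether
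$$U_\varepsilon(\Phi_0)=K\Phi_0(0)\,\varepsilon^{-2}+A\varepsilon^{-5/3}-W(\Psi_2\chi)\log\varepsilon+O(1).\tag{C.4}$$

*The coefficient—* The singular exponents are not integers, so finite parts are unaffected by smooth changes of variables. Setting $t_2=ut_1$ gives
$$W(\Psi_2\chi)=2\operatorname{Pf}\int_{\mathbb R}|u|^{-8/3}|1-u|^{4/3}\,\Psi_2(1,u)\,du.$$
Split the integral at $0$ and $1$ into analytically continued Beta functions. With $B_0=B(\frac13,\frac13)$,
$$W(t_1t_2\chi)=4B(-\tfrac23,\tfrac73)-2B(-\tfrac23,-\tfrac23)=-6B_0,$$
$$W\big((t_1-t_2)^2\chi\big)=4B(-\tfrac53,\tfrac{13}3)+2B(-\tfrac53,-\tfrac53)=\tfrac{84}5B_0.$$
Thus $(t_1+t_2)^2$ gives $-\frac{36}5B_0$, and $t_1^2+t_2^2$ gives $\frac{24}5B_0$. Eq. (4.2) gives $K=18B_0$.

Let $\hat f$ and $v$ be the functions of Eqs. (2.3) and (A.2) for the charges other than $x_j,x_{j+1},w_1,w_2$. Since $[2]=-1$, the function $\Phi_0$ is the integral over the remaining lines of $-\hat f/(2\nu^n)$ times
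$$\prod_{r=1,2}\prod_p\frac{\langle\xi+it_r,z_p\rangle^{-4e_p/3}}{\langle\xi,z_p\rangle^{-4e_p/3}}.$$
The quadratic Taylor term of this product is $-\frac89v^2(t_1+t_2)^2+\frac23v'(t_1^2+t_2^2)$. Applying $W(\,\cdot\,\chi)$ turns it into
$$\tfrac{32}5B_0v^2+\tfrac{16}5B_0v'=\tfrac8{15}K\big(\tfrac23v^2+\tfrac13v'\big).$$
The last bracket is the one in Eq. (A.2) at $a=2/3$. The terms of that identity belonging to the remaining lines are total derivatives. Hence $W(\Psi_2\chi)=\frac8{15}K\,\mathcal T_\xi\Phi_0(0)$.

Finally $K\Phi_0(0)=-C_1J_{\hat k}$, where $\hat k$ is obtained by deleting the two points and the two lines. In all three cases we have shown
$$J_k=-\mathbf 1_{k_j=2}\;C_1\varepsilon^{-2/3}\Big(1-\tfrac8{15}\varepsilon^2\log\varepsilon\;\mathcal T_\xi\Big)J_{\hat k}+A\varepsilon^{-1/3}+O(\varepsilon^{4/3}).\tag{C.5}$$
If $\{j,j+1\}$ is a block of $\tau$, Eq. (2.5) gives $M_k(\tau)=-\mathbf 1_{k_j=2}\,M_{\hat k}(\tau')$. By Eq. (3.10), therefore, $-\mathbf 1_{k_j=2}\,J_{\hat k}=\sum_\tau M_k(\tau)\mathcal P_{\tau'}$. Inserting this in Eq. (C.5) and inverting the matrix of Eq. (2.6) proves Theorem 3.
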